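# On the Spectral Stability of Periodic Waves of Non-Integrable Defocusing Schrödinger Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Periodic travelling waves of the one-dimensional defocusing Schrödinger equation are studied for a class of nonlinearities that contains $|\Psi|^{2p}\Psi$ for every $p\ge\frac12$. All such waves are proven to be spectrally stable on the whole line, with no restriction on amplitude, wavelength or phase. This was previously known for the cubic equation, where it follows from integrability. The proof is based on weighted moments of an inverse Gram matrix. It also shows that the Whitham modulation system is strictly hyperbolic at every wave with nonzero current.

## 1 Introduction

The defocusing nonlinear Schrödinger equation
$$i\Psi_t+\Psi_{xx}=f(|\Psi|^2)\Psi\tag{1}$$
is a basic model for optical media, condensates and superfluids. Besides the cubic case, the powers $f(\rho)=\rho^p$ with $p=2$ (quintic) and $p=2/3$ (unitary Fermi gas) are in common use. The periodic travelling waves of (1) are the building blocks of modulation theory [17] and of dispersive shock waves [7], so it is natural to ask whether they are stable under localized perturbations. A periodic wave can be destabilized by long modulations, or by eigenvalue collisions away from the origin of the spectral plane [5]. Both mechanisms have to be excluded.

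For the cubic equation the answer is known. Rowlands [16] treated long modulations, and Pavlov [14] diagonalized the modulation system. Gallay and Hărăguş proved spectral stability of small waves [8] and co-periodic orbital stability of all waves [9]. The question of spectral stability of large waves, left open in [8], was answered by Bottman, Deconinck and Nivala [3] by means of the Lax pair. Further results for real profiles are given in [10, 11].

For general nonlinearities the closest works are those of Leisman, Bronski, Johnson and Marangell [13] and of Audiard and Rodrigues [1]. The former obtain a normal form for the spectrum near the origin. The latter derive co-periodic stability and side-band instability criteria, and evaluate them for small amplitudes and for large periods. Hyperbolicity of the modulation system is also the main assumption in El's theory of non-integrable dispersive shocks [6]. To our knowledge, spectral stability of all periodic waves has not been established for any non-cubic power.

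This paper settles the question for all $p\ge\frac12$. Its contributions are

- a proof that every periodic wave of (1) is spectrally stable on the line, for all nonlinearities of Definition 2.1,
- a definiteness theorem for moments of an inverse Gram matrix, valid at every amplitude,
- a convexity argument that controls the Floquet multipliers away from the origin,
- strict hyperbolicity of the Whitham system at all waves with nonzero current.

Several tools are classical. Continuing multipliers by their signature is Krein's method [18], and counting eigenvalues of negative energy is standard for periodic waves [12]. The link between the Whitham system and the spectrum near the origin is known [1, 2], and we rederive the part that is needed.

Sec. 2 introduces the waves and Sec. 3 the two stability properties. The spectral problem is rewritten with a Gram matrix in Sec. 4, and the definiteness theorem is proven in Sec. 5. It is applied to long modulations in Sec. 6 and to the full spectrum in Sec. 7. Waves without current are treated in Sec. 8, which also states the main theorem.

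## 2 Periodic Waves

**Definition 2.1 (Strongly Defocusing Nonlinearity).** The function $f$ is called *strongly defocusing* if $g(r)=f(r^2)$ belongs to $C^3(0,\infty)$ and
$$g'>0,\qquad g''\ge0,\qquad (rg)'''\ge0 .\tag{2}$$

All positive combinations of powers $\rho^p$ with $p\ge\frac12$ are of this type. We assume (2) throughout. Then $f$ extends continuously to $0$, and $\Psi\mapsto f(|\Psi|^2)\Psi$ is $C^1$. The primitive $F(\rho)=\int_0^\rho f$ is strictly convex.

**Definition 2.2 (Periodic Wave).** A solution $\Psi=e^{i(cx/2-(\mu+c^2/4)t)}\psi(x-ct)$ with $c,\mu\in\mathbb R$ and
$$\psi''=(f(|\psi|^2)-\mu)\psi$$
is called a *periodic wave* if $\rho=|\psi|^2$ is non-constant and periodic. Its minimal period is denoted by $L$.

We regard $\psi$ as a vector in $\mathbb R^2$ and write $J$ for the rotation by $\pi/2$. The Euclidean product $\langle\cdot,\cdot\rangle$ is extended bilinearly to $\mathbb C^2$, and $\Omega(a,b)=\langle Ja,b\rangle$. The current $j=\langle J\psi,\psi'\rangle$ and the quantity $E=|\psi'|^2-F(\rho)+\mu\rho$ are constant, and
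$$\rho'^2=4R(\rho),\qquad \rho''=2R'(\rho),\qquad R(\rho)=\rho F(\rho)-\mu\rho^2+E\rho-j^2 .$$
Hence $\rho$ oscillates between two simple zeros $\rho_1<\rho_2$ of $R$, and $\rho_1>0$ if $j\neq0$. We place these extrema at the *turning points* $x_1=0$ and $x_2=\ell=L/2$. The density is even about both points, and $\psi(x+L)=\mathcal R\psi(x)$ with a rotation $\mathcal R$.

## 3 Stability Properties

Both properties below are Galilean invariant, so it suffices to study waves with $c=0$.

### 3.1 Spectral Stability

Linearizing (1) about $e^{-i\mu t}\psi$ leads to the spectral problem
$$\lambda Jv=\mathcal Lv:=-v''+(f(\rho)-\mu)v+2f'(\rho)\langle\psi,v\rangle\psi .\tag{3}$$

**Definition 3.1 (Spectral Stability).** A periodic wave is *spectrally stable* if the spectrum of $J^{-1}\mathcal L$ in $L^2(\mathbb R;\mathbb C^2)$ lies on the imaginary axis.

By Floquet theory, $\lambda$ belongs to the spectrum if and only if (3) has a *Floquet solution*, that is, a solution $v\neq0$ with $v(x+L)=e^{i\theta}\mathcal Rv(x)$ for some real exponent $\theta$. The same solutions govern bounded and subharmonic perturbations.

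**Observation 3.1.** *The existence of a Floquet solution with $\operatorname{Re}\lambda\neq0$ persists under small changes of $\theta$ and of the wave.*

Indeed, these $\lambda$ are zeros of the characteristic determinant of the monodromy matrix, which is entire in $\lambda$ and continuous in the data. It has no zeros for large $|\operatorname{Re}\lambda|$, because $J^{-1}\mathcal L$ is a bounded perturbation of a skew-adjoint operator. Hurwitz's theorem then applies.

### 3.2 Hyperbolicity

For $j\ne0$ the waves are parametrized by $(E,\mu,j,c)$. With integrals taken over one period, let
$$U=\Big(L,\ \int\rho,\ \int\frac j\rho+\frac{cL}2,\ jL+\frac c2\int\rho\Big),\qquad V=\Big(-c,\ 2j,\ \mu-\frac{c^2}4,\ E+cj\Big).$$
The Whitham system consists of the conservation of waves and the averaged conservation laws for mass, phase gradient and momentum:
$$\partial_t\frac1L+\partial_x\frac cL=0,\qquad \partial_t\frac{U_a}L+\partial_x\Big(\frac{cU_a}L+V_a\Big)=0,\quad a=2,3,4 .$$
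A number $c+\gamma$ is a characteristic speed exactly if some nonzero variation of the parameters satisfies
$$\gamma\,\delta U=L\,\delta V .\tag{4}$$

**Definition 3.2 (Strict Hyperbolicity).** The Whitham system is *strictly hyperbolic* at a wave if it has four distinct, real characteristic speeds there.

## 4 Gramian Formulation

In Secs. 4–7 we assume $j\ne0$.

### 4.1 First-Order System

The functions $k_1=J\psi$ and $k_2=\psi'$ satisfy $\mathcal Lk_a=0$. Their Gram matrix and its inverse are
$$\Gamma=\begin{pmatrix}\rho&j\\ j&|\psi'|^2\end{pmatrix},\qquad \det\Gamma=R(\rho),\qquad N=\Gamma^{-1}.$$
The matrix $N$ is positive definite between the turning points. At $x_i$ it is singular in the direction $e_i=(-j,\rho_i)$. The vectors $n_i=(\rho_i,j)$ are orthogonal to $e_i$, and $n_1,n_2$ are linearly independent.

For a solution $v$ of (3) we set $\lambda=2i\omega$ and
$$y_a=\langle k_a,v'\rangle-\langle k_a',v\rangle,\qquad v=q_1k_1+q_2k_2,\qquad z=i\omega Jq .$$
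Since $\langle k_1,k_2'\rangle=\langle k_1',k_2\rangle$, we have $y=\Gamma q'$. Moreover, (3) gives $y_a'=-\lambda\langle k_a,Jv\rangle$, and $\langle k_1,Jk_2\rangle=\rho'/2$. Thus $Y=(y,z)$ solves
$$y'=\rho'z,\qquad z'=i\omega JNy .\tag{5}$$
Floquet solutions correspond to $Y(x+L)=e^{i\theta}Y(x)$, and stability means that they exist only for real $\omega$.

The following facts are verified in Appendix A.

**Theorem 4.1.** *Let $s=x-x_i$.*

*(i) There is $\nu_i>0$ with $N=\nu_ie_ie_i^T/s^2+O(1)$. The function $y$ is $C^2$, satisfies $\langle e_i,y'(x_i)\rangle=0$, and*
$$z=-i\omega\nu_i\langle e_i,y(x_i)\rangle\,Je_i/s+z(x_i)+O(s).$$
*This expansion defines the regular value $z(x_i)$.*

*(ii) Every value $Y(x_i)\in\mathbb C^4$ determines a unique solution, which is entire in $\omega$. For $\omega=0$ it is a function $y$ linear in $\rho$, with $z=dy/d\rho$.*

*(iii) If $Y$ is a solution for $\omega$, then $Y(2x_i-x)$ is a solution for $-\omega$, and $\overline Y$ is a solution for $-\bar\omega$.*

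### 4.2 Energy and Monodromy

Integrands of the form $c/s^2+O(1)$ are integrated in the sense of Hadamard: we cut off at $|s|=\varepsilon$, discard the terms in $1/\varepsilon$, and let $\varepsilon\to0$. This is denoted by $\mathrm{f.p.}\!\int$.

Consider the symmetric bilinear form $B(Y,\hat Y)=\Omega(y,\hat z)-\Omega(z,\hat y)$, which has signature $(2,2)$. For solutions with parameters $\omega$ and $\hat\omega$, differentiation gives
$$B(Y,\hat Y)\Big|_a^b=i(\omega+\hat\omega)\ \mathrm{f.p.}\!\int_a^b\langle Ny,\hat y\rangle\,dx .\tag{6}$$
This also holds with regular values at turning points. The additional constant terms vanish there, because $y'(x_i)$ and the pole of $\hat z$ are both parallel to $Je_i$.

**Definition 4.1 (Energy).** On the $C^2$ functions with $y(x+L)=e^{i\theta}y(x)$ and $\langle e_i,y'(x_i)\rangle=0$, the *energy* is the Hermitian form
$$\mathcal E(y,\hat y)=\mathrm{f.p.}\!\int_0^L\langle Ny,\overline{\hat y}\rangle\,dx,\qquad \mathcal E(y)=\mathcal E(y,y).$$

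**Theorem 4.2.** *Fix $\theta$.*

*(i) If $y\ne0$ and $\langle e_i,y(x_i)\rangle=0$ for $i=1,2$, then $\mathcal E(y)>0$. Hence there is no three-dimensional subspace on which $\mathcal E\le0$.*

*(ii) Floquet solutions satisfy $(\omega-\overline{\hat\omega})\,\mathcal E(y,\hat y)=0$. For distinct frequencies their $y$-components are linearly independent.*

*Proof.* In (i) the integrand is bounded and nonnegative, and every three-dimensional space contains a nonzero function obeying the two constraints. The identity in (ii) is (6) applied to $Y$ and $\overline{\hat Y}$. Independence holds because, on $(0,\ell)$, $y$ is an eigenfunction of $y\mapsto\Gamma J^{-1}(y'/\rho')'$ with eigenvalue $i\omega$. ∎

Let $T(\omega)$ map $Y(0)$ to $Y(\ell)$, and let the monodromy matrix $M(\omega)$ map $Y(0)$ to $Y(L)$. Reflection about $\ell$ gives $M(\omega)=T(-\omega)^{-1}T(\omega)$. Together with (6) this yields
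$$B(MY,\hat Y)=B(TY,T\hat Y),\qquad \overline{M(\omega)}=M(\omega)^{-1}\quad(\omega\in\mathbb R).\tag{7}$$
In particular, $M$ is symmetric with respect to $B$. Liouville's formula for (3) gives $\det M=1$.

### 4.3 Moment Matrices

**Definition 4.2 (Moment Matrix).** For a smooth function $u$ on $[\rho_1,\rho_2]$ we set
$$\mathcal H(u)=\mathrm{f.p.}\!\int_0^\ell u(\rho)\,N\,dx .$$

Two properties follow from Theorem 4.1(i), because the integrals involved converge.

- **(M1)** If $u\ge\hat u$ with equality at $\rho_1$ and $\rho_2$, then $\mathcal H(u)\ge\mathcal H(\hat u)$.
- **(M2)** If $u\ge0$, $u\not\equiv0$ and $u(\rho_2)=0$, then $\langle\mathcal H(u)n_1,n_1\rangle>0$. The same holds with the indices exchanged.

## 5 Definiteness of a Moment Matrix

Although $N$ is positive, the finite part can make $\mathcal H(u)$ negative for a positive weight $u$. The next theorem is the only step of the argument that needs the convexity conditions in (2).

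**Theorem 5.1.** *There is a linear function $w$, positive on $[\rho_1,\rho_2]$, such that $\mathcal H(w^2)$ is negative definite.*

*Proof.* Write $\rho=\alpha\rho_1+\beta\rho_2$ with $\alpha=\cos^2\frac\tau2$, $\beta=\sin^2\frac\tau2$, and let $r_i=\sqrt{\rho_i}$. With the second divided difference of $F$, define
$$K(\rho)=\frac{\rho_1\rho_2}{j^2}F[\rho_1,\rho_2,\rho]>0,\qquad G=1-\rho K .$$
The function $|\psi'|^2=F-\mu\rho+E$ equals $j^2/\rho_i$ at $\rho_i$. It differs from its chord by $-(\rho-\rho_1)(\rho_2-\rho)F[\rho_1,\rho_2,\rho]$. This gives
$$R=\frac{j^2}{\rho_1\rho_2}(\rho-\rho_1)(\rho_2-\rho)\,G,$$
so $G>0$ on $[\rho_1,\rho_2]$. In the coordinates $a_i=\langle e_i,y\rangle/r_i$ on $\mathbb R^2$ it also gives
$$R\,\langle Ny,y\rangle=W(a):=\alpha a_1^2+\beta a_2^2-\alpha\beta K\,(r_2a_1-r_1a_2)^2 .$$
Near a turning point, $\tau-\tau(x_i)$ is an odd function of $s$, so the change of variable does not affect finite parts. Hence, with a constant $c_0>0$,
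$$\langle\mathcal H(u)y,y\rangle=c_0\ \mathrm{f.p.}\!\int_0^\pi\frac{u\,W(a)}{G^{3/2}}\,\frac{d\tau}{\alpha\beta},\qquad \mathrm{f.p.}\!\int_0^\pi\frac{d\tau}\alpha=\mathrm{f.p.}\!\int_0^\pi\frac{d\tau}\beta=0 .\tag{8}$$

*Step 1: a pointwise bound.* Put $K_i=K(\rho_i)$, $X_i=\sqrt{G(\rho_i)}$ and
$$X=\alpha X_1+\beta X_2,\qquad W_*=W(X_1,X_2),\qquad \varphi=\frac{XW_*}{G^{3/2}} .$$
Then $\varphi(\rho_i)=1$. We claim that $\varphi<1$ on $(\rho_1,\rho_2)$.

Let $\bar G=\alpha X_1^2+\beta X_2^2$ be the chord of $G$. Theorem B.1 states that
$$r_1K_1\le r_2K_2,\qquad \bar G-G\le\tfrac12\alpha\beta K\,(r_2-r_1)^2 .\tag{9}$$
The first inequality implies $X_2\le X_1$. Since $1-X_i=\rho_iK_i/(1+X_i)$, it also implies $r_2(1-X_1)\le r_1(1-X_2)$, that is, $r_2X_1-r_1X_2\ge r_2-r_1$. We now use $X^2\le\bar G$ and the inequality of arithmetic and geometric means. In the interior,
$$\varphi^{2/3}G=(X^2W_*^2)^{1/3}\le\frac{X^2+2W_*}3\le\bar G-\tfrac23\alpha\beta K\,(r_2-r_1)^2<G .$$
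This proves the claim.

*Step 2: a negative combination.* In the coordinates $b_i=a_i/X_i$, write the quadratic forms of $\mathcal H(\alpha X)$ and $\mathcal H(\beta X)$ as
$$Q_k(b)=A_kb_1^2+2B_kb_1b_2+C_kb_2^2,\qquad k=1,2 .$$
By (8) and Step 1,
$$Q_1(1,1)=c_0\int_0^\pi\frac{\varphi-1}\beta\,d\tau<0,\qquad Q_2(1,1)=c_0\int_0^\pi\frac{\varphi-1}\alpha\,d\tau<0 .$$
The coefficients $B_1,C_1,A_2,B_2$ are convergent integrals of positive functions. From $2b_1b_2\le b_1^2+b_2^2$ we get
$$Q_1(b)\le(B_1+C_1)(b_2^2-b_1^2)+Q_1(1,1)\,b_1^2,$$
$$Q_2(b)\le(A_2+B_2)(b_1^2-b_2^2)+Q_2(1,1)\,b_2^2 .$$
Therefore $\mathcal H(X\tilde X)<0$ for the positive linear function $\tilde X=(A_2+B_2)\alpha+(B_1+C_1)\beta$.

Let $w$ be the linear function that agrees with $(X\tilde X)^{1/2}$ at both end points. The Cauchy–Schwarz inequality gives $w^2\le X\tilde X$, and (M1) gives $\mathcal H(w^2)<0$. ∎

We fix this $w$ and normalize it by $w(\rho_1)=1$. We split $w=w_1+w_2$ into linear functions with $w_1(\rho_2)=w_2(\rho_1)=0$, and set $\tilde w=w_1-w_2$. By (M1),
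$$\mathcal H(\tilde w^2)\le\mathcal H(w_1^2)+\mathcal H(w_2^2)\le\mathcal H(w^2)<0 .$$
Combining this with (M2), we obtain
$$\mathcal H(w_1^2)\text{ is positive on }n_1\text{ and negative on }n_2,\quad\text{and conversely for }\mathcal H(w_2^2).\tag{10}$$

## 6 Long Modulations

### 6.1 The Symmetric Pencil

We identify $\mathbb R^4$ with the real solutions for $\omega=0$, that is, with the linear functions $y(\rho)$. Let $H$ be the restriction of $\mathcal E$ to this space. For scalar linear functions $u,\hat u$ and vectors $e,\hat e\in\mathbb R^2$,
$$H(ue,\hat u\hat e)=2\langle\mathcal H(u\hat u)e,\hat e\rangle,\qquad B(ue,\hat u\hat e)=(u\hat u_\rho-u_\rho\hat u)\,\Omega(e,\hat e).$$

**Theorem 6.1.** *The polynomial $\det(H-\sigma B)$ has four real roots $\sigma_1<\sigma_2<0<\sigma_3<\sigma_4$. On the corresponding eigenvectors, $B$ has the signs $+,-,+,-$.*

*Proof.* The form $H$ is negative on $w\mathbb R^2$. By Theorem 4.2(i) it is positive on the span of $w_1n_1$ and $w_2n_2$. Hence $H-\sigma B$ has two negative and two positive directions at $\sigma=0$. The same is true for large $|\sigma|$.

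By (10), the matrix $C=\mathcal H(w\tilde w)=\mathcal H(w_1^2)-\mathcal H(w_2^2)$ is indefinite. So there are $\eta>0$ and real vectors $e_\pm\neq0$ with $Ce_\pm=\pm\eta Je_\pm$. The constant $\tilde ww_\rho-\tilde w_\rho w$ is nonzero. Thus there are two values $\sigma_\pm$ of opposite sign such that $\tilde we_\pm$ is orthogonal to $w\mathbb R^2$ with respect to $H-\sigma_\pm B$.

The form $B$ vanishes on $w\mathbb R^2$ and on the line through $\tilde we_\pm$, while $H$ is negative on both. So $H-\sigma_\pm B$ has three negative directions. It is positive on $w_1n_1$, so it is nondegenerate.

As $\sigma$ increases, the negative index therefore takes the values $2,3,2,3,2$, and the determinant changes sign four times. In a basis of eigenvectors $Y_k$ the pencil is diagonal with entries $(\sigma_k-\sigma)B(Y_k,Y_k)$. This determines the signs. ∎

### 6.2 Hyperbolicity

**Corollary 6.1.** *The Whitham system is strictly hyperbolic at every wave with $j\neq0$. Two of its speeds lie on each side of $c$.*

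*Proof.* Take $c=0$. To a variation of the parameters we assign the linear function $y=y^0+\rho z$ with
$$y^0=\big(\delta j,\ \tfrac12(\delta E+j\,\delta c)\big),\qquad z=\tfrac12(\delta c,\,-\delta\mu).$$
Then $\delta R=2R\,(Ny)_2$ and $(Ny)_1=\big(y_1-j(Ny)_2\big)/\rho$. Hadamard's differentiation rule $\delta\int u(\rho)\,dx=-\frac12\,\mathrm{f.p.}\!\int u\,\delta R\,R^{-1}dx$ gives
$$\delta U=\mathrm{f.p.}\!\int_0^L\big(-(Ny)_2,\ -\rho(Ny)_2,\ (Ny)_1,\ \rho(Ny)_1\big)\,dx,\qquad \delta V=2(-z_1,\ y^0_1,\ -z_2,\ y^0_2).$$
Pairing these with $(-\hat y^0_2,-\hat z_2,\hat y^0_1,\hat z_1)$ yields $H(y,\hat y)$ and $-2B(y,\hat y)$, respectively. So (4) becomes $(\gamma H+2LB)y=0$, and the speeds are $c-2L/\sigma_k$. ∎

## 7 Spectral Stability: Nonzero Current

By (6) we have $M(\omega)=I+i\omega B^{-1}H+O(\omega^2)$. By (7), the spectrum of $M(\omega)$ for real $\omega$ is symmetric with respect to the unit circle. Theorem 6.1 thus gives four distinct unimodular eigenvalues for small $\omega>0$.

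Let $(0,\omega_*)$ be the maximal interval on which this persists. We write the eigenvalues as $\zeta_k=e^{i\theta_k(\omega)}$ with $\theta_k=\sigma_k\omega+O(\omega^2)$. Then
$$\theta_1<\theta_2<\theta_3<\theta_4<\theta_1+2\pi,\qquad \theta_1+\theta_2+\theta_3+\theta_4=0 .\tag{11}$$

The number $\omega_*$ is finite. After rescaling $x$ by $\sqrt{2\omega}$, equation (3) is a uniform $O(1/\omega)$ perturbation of a constant system with eigenvalues $\pm1,\pm i$. By roughness of exponential dichotomies [4], it has unbounded solutions for large $\omega$. The $\theta_k$ extend continuously to $\omega_*$, where at least one inequality in (11) becomes an equality.

By (7), the eigenvectors $Y_k(\omega)$ can be chosen real and continuous, and they are $B$-orthogonal. We normalize them so that $B(Y_k,Y_k)=1,-1,1,-1$. Applying (6) to two nearby frequencies and passing to the limit gives
$$\mathcal E(y_k)=\theta_k'(\omega)\,B(Y_k,Y_k).\tag{12}$$

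We will show that the collision at $\omega_*$ is $\theta_4=\theta_1+2\pi$.

### 7.1 Convexity

For $\omega\ge0$ and $\kappa\in\mathbb R$, let $(\mathsf Y,\mathsf Z)$ be the $2\times2$ matrix solution of (5) with $\mathsf Y(0)=I$ and $\mathsf Z(0)=\kappa I$. Define
$$\Xi=\det\mathsf Y,\qquad \mathcal N(x)=\mathrm{f.p.}\!\int_0^x\Xi\,N\,dx .$$
The function $\Xi$ is a polynomial of degree at most two in $\kappa$. On $(0,\ell)$ we also regard it as a function of $\rho$.

**Theorem 7.1.** *The function $\Xi$ is real, and $\Xi'(x_i)=0$. The traceless part of $\mathsf Z\operatorname{adj}\mathsf Y$ equals $i\omega J\mathcal N$ on $[0,\ell]$. On $(0,\ell)$,*
$$2\,\Xi\,\Xi_{\rho\rho}-\Xi_\rho^2=-4\omega^2\det\mathcal N .\tag{13}$$

*Proof.* From (5),
$$\Xi_\rho=\operatorname{tr}(\mathsf Z\operatorname{adj}\mathsf Y),\qquad(\mathsf Z\operatorname{adj}\mathsf Y)'=i\omega\,\Xi\,JN+\rho'\det\mathsf Z\cdot I .$$
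The residue of $\mathsf Z$ at $x_i$ is $\mathsf Z_{-1}=-i\omega\nu_iJe_ie_i^T\mathsf Y(x_i)$, and $\mathsf Y'(x_i)=\rho''(x_i)\mathsf Z_{-1}$. Since $Je_ie_i^T$ is traceless, $\Xi'(x_i)=0$. Since $\det\mathsf Z_{-1}=0$, the regular value of $\mathsf Z\operatorname{adj}\mathsf Y$ is the product of the regular values.

Integrating the traceless part and differentiating the trace, we find
$$\mathsf Z\operatorname{adj}\mathsf Y=\tfrac12\Xi_\rho I+i\omega J\mathcal N,\qquad \Xi_{\rho\rho}=2\det\mathsf Z .$$
Taking determinants gives (13).

By (6), any two columns satisfy $B(Y,\overline{\hat Y})=0$ for all $x$. Where $\Xi\ne0$, the antisymmetric part of this identity says that the trace $\Xi_\rho/\Xi$ of $\mathsf Z\mathsf Y^{-1}$ is real. For small $|\kappa|$ and $\omega$ the function $\Xi$ has no zeros, and $\Xi(0)=1$, so $\Xi$ is real. The general case follows by analyticity in $(\kappa,\omega)$. ∎

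For $u=\sqrt\Xi$, equation (13) has the Ermakov–Pinney form [15] $u^3u_{\rho\rho}=-\omega^2\det\mathcal N$.

**Definition 7.1 (Admissible Root).** A solution $\kappa$ of $\Xi(\ell)=w(\rho_2)^2$ is called a *root*. It is *admissible* if $\Xi\ge0$ on $[0,\ell]$ and $\mathcal N(\ell)<0$.

**Theorem 7.2.** *An admissible root has $\det\mathcal N<0$ on $(0,\ell)$. If $\omega>0$, then*
$$0<\Xi\le w^2,\qquad \mathcal N(\ell)\le\mathcal H(w^2).\tag{14}$$

*Proof.* For $0<x<\ell$ we have the convergent integrals
$$\langle\mathcal N(x)n_1,n_1\rangle=\int_0^x\Xi\,\langle Nn_1,n_1\rangle>0,$$
$$\langle\mathcal N(x)n_2,n_2\rangle=\langle\mathcal N(\ell)n_2,n_2\rangle-\int_x^\ell\Xi\,\langle Nn_2,n_2\rangle<0 .$$
So $\det\mathcal N<0$. For $\omega>0$ the right-hand side of (13) is therefore positive. This excludes zeros of $\Xi$ and shows that $\sqrt\Xi$ is convex in $\rho$. It agrees with $w$ at both end points, so $\Xi\le w^2$. Finally, $w^2-\Xi=O(s^2)$ at both turning points, and
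$$\mathcal H(w^2)-\mathcal N(\ell)=\int_0^\ell(w^2-\Xi)N\,dx\ge0 .\qquad∎$$

**Corollary 7.1.** *Among the pairs $(\kappa,\omega)$ of a root and a positive frequency, admissibility is an open and closed condition. Admissible roots are bounded, locally uniformly in $\omega>0$.*

*Proof.* The first statement follows from (14). The coefficient of $\kappa^2$ in $\Xi$ is $(\rho-\rho_1)^2(1+o(1))$ as $x\to0$, so it is nonzero at some point. The bound $0<\Xi\le w^2$ at that point bounds $\kappa$. ∎

### 7.2 A Determinant Formula

For $0<\omega<\omega_*$ we introduce the numbers
$$D_1=\sin\tfrac{\theta_2-\theta_1}2\,\sin\tfrac{\theta_4-\theta_3}2,\qquad D_2=\sin\tfrac{\theta_3-\theta_2}2\,\sin\tfrac{\theta_4-\theta_1}2 ,$$
which lie in $(0,1]$.

**Theorem 7.3.** *There are real functions $d\neq0$ and $\chi$, continuous in $(\kappa,\omega)\in\mathbb R\times(0,\omega_*)$, such that*
$$\omega^2\det\mathcal N(\ell)=d^2\big(D_1\cos^2\chi-D_2\sin^2\chi\big),\tag{15}$$
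$$(\kappa-\hat\kappa)^2=2\,d\,\hat d\,\big(1-\cos(\chi-\hat\chi)\big),\tag{16}$$
*where $\hat d,\hat\chi$ are the values at $(\hat\kappa,\omega)$.*

*Proof.* In the coordinates $\xi_k$ of the basis $Y_k$ we have $B=\xi_1^2-\xi_2^2+\xi_3^2-\xi_4^2$. The plane $\Lambda_\kappa=\{(e,\kappa e):e\in\mathbb R^2\}$ is isotropic. It is therefore a graph $(\xi_2,\xi_4)=O(\xi_1,\xi_3)$ with $O$ orthogonal. After changing the sign of $Y_4$ if necessary, $O$ is a rotation by an angle $\chi$. Let $d$ be the determinant of the map $e\mapsto(\xi_1,\xi_3)$.

The pairing of $\Lambda_\kappa$ with $\Lambda_{\hat\kappa}$ by $B$ is $(\hat\kappa-\kappa)\Omega(e,\hat e)$, with determinant $(\kappa-\hat\kappa)^2$. In the new coordinates this determinant is $d\hat d\det(I-O^T\hat O)$. This is (16).

Next we compute the Gram determinant of $B(M\cdot,\cdot)$ on $\Lambda_\kappa$ in two ways. In the coordinates $\xi_k$ it equals
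$$d^2\big[(\zeta_1-\zeta_2)(\zeta_3-\zeta_4)\cos^2\chi+(\zeta_1-\zeta_4)(\zeta_3-\zeta_2)\sin^2\chi\big].$$
Since the $\theta_k$ add up to zero, this is $-4d^2(D_1\cos^2\chi-D_2\sin^2\chi)$.

On the other hand, (7) and Theorem 7.1 show that the form equals $2i\omega\langle\mathcal N\mathsf Ye,\mathsf Y\hat e\rangle/\Xi$, evaluated at $x=\ell$, whenever $\Xi(\ell)\ne0$. Its determinant is $-4\omega^2\det\mathcal N(\ell)$. By analyticity this value holds for all $(\kappa,\omega)$, and (15) follows. ∎

**Corollary 7.2.** *Let $\kappa_\pm$ be admissible roots with $\cos\chi_+\cos\chi_-<0$. Then*
$$D_1\,(\kappa_+-\kappa_-)^2\ge4\omega^2\det\mathcal H(w^2)>0 .\tag{17}$$

*Proof.* The sign condition gives $1-\cos(\chi_+-\chi_-)\ge2|\cos\chi_+\cos\chi_-|$. By (14) and (15), $D_1d_\pm^2\cos^2\chi_\pm\ge\omega^2\det\mathcal H(w^2)$. Insert both estimates into (16). ∎

### 7.3 The First Collision

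**Theorem 7.4.** *At $\omega=\omega_*$ we have $\theta_1<\theta_2<0<\theta_3<\theta_4=\theta_1+2\pi$.*

*Proof. Step 1: small frequencies.* For $\omega=0$ we have $\Xi=u_\kappa^2$ with $u_\kappa=1+\kappa(\rho-\rho_1)$. There are two simple roots $\kappa_-<\kappa_+$, given by $u_{\kappa_-}=\tilde w$ and $u_{\kappa_+}=w$, and both are admissible. They continue to roots for small $\omega>0$, with $\mathcal N(\ell)<0$.

The root $\kappa_+$ remains admissible because $w>0$. For $\kappa_-$, a zero of $\Xi$ could only occur near the zero of $\tilde w$. There $\det\mathcal N<0$ by Theorem 7.2 and continuity, so (13) excludes a zero. Thus $\kappa_-$ remains admissible as well.

Choose $\kappa_1$ with $u_{\kappa_1}=w_1$, and choose $\kappa_2$ large. Then $\kappa_-<\kappa_1<\kappa_+<\kappa_2$. By (10), $\det\mathcal N(\ell)<0$ at $\kappa_1$ and $\kappa_2$ for small $\omega$, whereas $\det\mathcal N(\ell)>0$ at $\kappa_\pm$.

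By (16), $\chi$ is injective modulo $2\pi$, so the four angles are in cyclic order. The set where (15) is positive consists of two opposite arcs, on which $\cos\chi$ has opposite signs. The angles $\chi_\pm$ must lie in different arcs. Hence $\cos\chi_+\cos\chi_-<0$.

*Step 2: continuation.* Suppose that $\kappa_\pm$ continue as distinct admissible roots on an interval $(0,\omega_1)$ with $\omega_1\le\omega_*$. By (15), $\cos\chi_\pm$ cannot vanish there, so (17) holds on the whole interval.

Assume $\omega_1<\omega_*$. As $\omega\to\omega_1$, the roots stay bounded by Corollary 7.1, and they stay separated by (17). So they accumulate at two distinct admissible roots for $\omega_1$. The polynomial $\Xi(\ell)-w(\rho_2)^2$ does not vanish identically at $\omega_1$, since otherwise its admissible roots would form a nonempty, open, closed and bounded subset of $\mathbb R$. Its two roots are therefore simple, and the branches $\kappa_\pm$ extend beyond $\omega_1$ as admissible roots.

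Consequently (17) holds on $(0,\omega_*)$, with $\kappa_\pm$ bounded near $\omega_*$. This gives $D_1(\omega_*)>0$, so $\theta_1<\theta_2$ and $\theta_3<\theta_4$ at $\omega_*$.

*Step 3: the inner pair.* Suppose that $\theta_3$ has a first zero $\omega_1\in(0,\omega_*]$. Then $\theta_3'<0$ along a sequence tending to $\omega_1$, and $\mathcal E(y_3)<0$ there by (12). Eigenvectors of unit length converge along a subsequence. The limit is a Floquet solution with $\theta=0$, frequency $\omega_1\neq0$ and $\mathcal E\le0$.

By Theorem 4.2(ii), this solution is independent of and orthogonal to the space $w\mathbb C^2$ of solutions with frequency $0$, on which $\mathcal E<0$. This contradicts Theorem 4.2(i). Hence $\theta_3>0$ on $(0,\omega_*]$, and in the same way $\theta_2<0$.

The only inequality in (11) that can fail at $\omega_*$ is therefore the last one. ∎

### 7.4 Stability

**Corollary 7.3.** *Every periodic wave with $j\ne0$ is spectrally stable.*

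*Proof.* Let $\theta_*=\theta_4(\omega_*)$. A value $\theta\in(0,\theta_*)$ is first reached by $\theta_4$ with $\theta_4'\ge0$. A value $\theta\in(\theta_*-2\pi,0)$ is first reached by $\theta_1$ with $\theta_1'\le0$. In both cases (12) gives a Floquet solution with $\omega>0$ and $\mathcal E\le0$.

Complex conjugation reverses $\theta$ and $\omega$. So for every $\theta\notin\{0,\pm\theta_*\}$ modulo $2\pi$ there are two Floquet solutions with $\mathcal E\le0$ and real frequencies of opposite sign.

A further Floquet solution with this exponent and $\omega\notin\mathbb R$ would have $\mathcal E=0$. By Theorem 4.2(ii), the three solutions would be independent and mutually orthogonal, which contradicts Theorem 4.2(i). The finitely many remaining exponents are covered by Observation 3.1. ∎

## 8 Spectral Stability: Zero Current

### 8.1 The Main Theorem

**Theorem 8.1.** *Let $f$ be strongly defocusing, for instance $f(\rho)=\rho^p$ with $p\ge\frac12$. Then every periodic wave of (1) is spectrally stable.*

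*Proof.* By Corollary 7.3 only the case $j=0$ remains. After a translation and a rotation, $\psi(0)=\sqrt{\rho_2}$ and $\psi'(0)=0$. Let $\psi_\varepsilon$ solve the profile equation with the same value at $0$ and with $\psi_\varepsilon'(0)=i\varepsilon$. Its current is $\varepsilon\sqrt{\rho_2}\neq0$.

The critical points of $\rho$ are nondegenerate. For small $\varepsilon$, the function $\psi_\varepsilon$ is therefore a periodic wave, and its period and rotation converge to those of $\psi$. The coefficients of (3) converge uniformly on bounded intervals, because the nonlinearity is $C^1$. By Observation 3.1, an instability of $\psi$ would carry over to $\psi_\varepsilon$, contrary to Corollary 7.3. ∎

### 8.2 Summary

Table 1 lists the results for strongly defocusing nonlinearities. None of them requires a condition on the amplitude or the period.

| Property | $j\neq0$ | $j=0$ |
|---|---|---|
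| Spectral stability on the line | Corollary 7.3 | Theorem 8.1 |
| Strict hyperbolicity of the Whitham system | Corollary 6.1 | not treated |

*Table 1: Overview of the results.*

## 9 Conclusion

We have shown that the spectral stability of periodic waves of the defocusing Schrödinger equation does not depend on integrability. It holds for all powers $p\ge\frac12$ and their positive combinations, including the quintic and the defocusing cubic-quintic equation. A pointwise inequality for the profile makes a moment of the inverse Gram matrix definite. This excludes modulational instability, and a convexity argument extends the conclusion to all Floquet exponents.

The exponents $0<p<\frac12$ are not covered, since the proof of (9) uses (2). Genuine nonlinearity of the Whitham system and nonlinear stability are not addressed here.

## Appendix A: Turning Points

This appendix proves Theorem 4.1. For $j\neq0$ the profile does not vanish, and $\rho$ is $C^5$ and even about $x_i$.

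*(i)* We have $R=\frac14\rho''(x_i)^2s^2+O(s^4)$ and $\operatorname{adj}\Gamma=e_ie_i^T/\rho_i+O(s^2)$, which gives the expansion of $N$. The relation $y_a'=-\lambda\langle k_a,Jv\rangle$ shows that $y$ is $C^2$. Since $\rho_ik_2=jk_1$ at $x_i$, it also shows that $\langle e_i,y'(x_i)\rangle=0$.

Because $\det(k_1,k_2)=-\rho'/2$, the function $sq$ is $C^2$. Thus $q=q_{-1}/s+q_0+O(s)$, with the same constants on both sides of $x_i$. The equation $q'=Ny$ gives $q_{-1}=-\nu_i\langle e_i,y(x_i)\rangle e_i$.

*(ii)* The map $(v,v')(x_i)\mapsto(y(x_i),q_0)$ is linear, real and independent of $\lambda$. If its value is zero, then $q$ is $C^1$ and vanishes at $x_i$. Hence $v(x_i)=0$ and $v'(x_i)$ is parallel to $k_1(x_i)$, and $y_1(x_i)=0$ forces $v'(x_i)=0$. So the map is an isomorphism, and $v$ is entire in $\omega$ for fixed data $(y(x_i),q_0)$.

Prescribing $z(x_i)$ instead of $q_0$ introduces a factor $1/\omega$. For $\omega=0$, the data $(0,q_0)$ give a constant combination of $k_1$ and $k_2$, for which $y\equiv0$. So $y$ and $z=i\omega Jq$ have no pole at $\omega=0$, and their limits satisfy $y'=\rho'z$ and $z'=0$.

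*(iii)* Let $\Sigma$ be the reflection of $\mathbb R^2$ that fixes $\psi(x_i)$. Then $\Sigma\psi(2x_i-x)=\psi(x)$ and $\Sigma J=-J\Sigma$. Thus $\Sigma v(2x_i-x)$ solves (3) with $-\lambda$, and its coordinates are $-q(2x_i-x)$. This proves the first statement. The second holds because (3) has real coefficients.

## Appendix B: Divided Differences

This appendix proves the inequalities (9). They are homogeneous in $K$, so we may take $K=F[\rho_1,\rho_2,\rho]$. We abbreviate
$$r=\sqrt\rho,\qquad S=r_1+r_2,\qquad m=r_1r_2,\qquad h=r_2-r_1,\qquad P=(r+r_1)(r+r_2)=r^2+Sr+m .$$

**Theorem B.1.** *Under (2) we have $r_1K_1\le r_2K_2$, and on $[\rho_1,\rho_2]$*
$$\big(\rho-\tfrac12\alpha\beta h^2\big)K\le\alpha\rho_1K_1+\beta\rho_2K_2 .\tag{18}$$

*Proof.* With $\Phi(r)=F(r^2)$ we have
$$PK=\Phi[r_1,r_2,r]-F[\rho_1,\rho_2].$$
Since $\Phi''''=2(rg)'''\ge0$, the function $PK$ is convex in $r$ and lies below its chord.

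For $F^0=\rho^{3/2}$ the same formula gives $PK^0=r+m/S$. The values $K_1$ and $K_2$ are the integrals of $F''$ against $(\rho_2-\rho)/(\rho_2-\rho_1)^2$ and $(\rho-\rho_1)/(\rho_2-\rho_1)^2$, respectively. The ratio $F''/(F^0)''=\frac23g'(r)$ is nondecreasing. Therefore $K_1/K_1^0\le K_2/K_2^0$.

It follows that the chord of $PK$ has the form
$$c_1(Sr+m)+c_2(r-r_1),\qquad c_1>0,\quad c_2\ge0 .$$
This is increasing, and $PK=2Sr_iK_i$ at $r_i$, so $r_1K_1\le r_2K_2$.

The factor $\rho-\frac12\alpha\beta h^2$ is positive, because $\rho\ge\beta\rho_2\ge\beta h^2$. Hence it suffices to prove (18) for the two functions $(Sr+m)/P$ and $(r-r_1)/P$.

For $K=(Sr+m)/P$, a direct computation gives
$$\rho K-\alpha\rho_1K_1-\beta\rho_2K_2=\frac{\alpha\beta h^2}2\cdot\frac{(Sr+m)^2+mr^2}{P^2}.$$
The last numerator is at most $(Sr+m)P$, which proves (18).

For $K=(r-r_1)/P$ we use $\alpha\beta h^2=(r-r_1)(r_2-r)P/S^2$. With $t=r_2-r\in[0,S]$, inequality (18) reduces to
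$$2S^2\le\frac Pr\,(S+t).$$
Since $P/r\ge r+S+r_1=2S-t$, the right-hand side is at least $2S^2+t(S-t)$. ∎
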